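\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools}
\usepackage{thmtools}
\usepackage[colorlinks,breaklinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\av}[1]{\big[\!\big[#1\big]\!\big]}

\title[Model reduction and the inverse cascade]{Stochastic model reduction and the inverse energy cascade for 2D hyperviscous fluids on a long torus}
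\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 2D Navier-Stokes equations with hyperviscosity of any order $s>1$ on a long torus, driven by a weak, translation invariant, white-in-time force. The large scales are shown to obey a closed gradient flow, and their law under any stationary measure satisfies a large deviation principle with an explicit free energy. We deduce that an inverse energy flux sets in at a sharp threshold. Far above the threshold, all the energy injected into the eddies reaches the size of the box, and their enstrophy goes to small scales. For $s=2$ and mirror symmetric forcing the resulting jet has a universal profile, given by the Gaussian isoperimetric function.
\end{abstract}

\maketitle

\section{Introduction}

We study an incompressible fluid, stirred at unit scale by a random force, on the long torus $\T^2_\epsilon=\T\times\epsilon^{-1}\T$, where $\T=\R/2\pi\Z$ and $\epsilon\in(0,1)$. Its vorticity $\xi=\xi^\epsilon(t,x,y)$ solves
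\begin{align}\label{eq:E}\tag{E}
\begin{cases}
d\xi+u\cdot\nabla\xi\,dt+(-\Delta)^s\xi\,dt=\delta\,dW,\\
u=K\ast\xi=-\nabla^\perp(-\Delta)^{-1}\xi,
\end{cases}
\qquad \delta=a\,\epsilon^{s-1}.
\end{align}
Here $s>1$ and $a>0$ are parameters, and
\[
W_t(x,y)=\sum_{k=(j,p)\in(\Z\times\epsilon\Z)\setminus\{0\}}|k|\sqrt{2\epsilon\, q(k)}\;e^{i(jx+py)}\beta^k_t .
\]
The $\beta^k$ are complex Brownian motions with $\E|\beta^k_t|^2=t$, independent except that $\beta^{-k}$ is the conjugate of $\beta^k$. On the spectrum of the force we assume throughout:
\begin{itemize}
\item[(\textbf{A1})] $q:\Z\times\R\to[0,\infty)$ is continuous, even, and decays faster than any power. Moreover $q(0)>0$ and $\Ein:=\sum_{j\neq0}\int_\R q(j,p)\,dp>0$.
\end{itemize}
The condition $q(0)>0$ says that the covariance of the force has non-zero integral. We write $\bar f$ for the average of $f$ in $x$, and $\tilde f=f-\bar f$. We call $\bar u=(\bar u_1,0)$ the \emph{mean flow} and $\tilde u$ the \emph{eddies}. To leading order, $\delta^2\Ein$ is the energy injected into the eddies per unit time and area.

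Kraichnan \cite{Kr67} predicted that in two dimensions the injected energy travels to larger scales, and that in a finite box it condenses into a flow of the size of the box. A reduced model for the large scales ought to reproduce this transfer. Flandoli and Pappalettera \cite{FlPa21} derived the Euler equations with transport noise from a postulated two-scale system. They observed that their reduction loses the inverse cascade, and they singled out the correct transfer of energy between scales as the most important open problem in stochastic model reduction.

We solve this problem for \eqref{eq:E}. The reduced model is deduced from the equation itself, with no splitting hypothesis. We then use it to prove the inverse transfer for the stationary solutions of the full equation.

To describe the reduced model, introduce the slow variables $T=\epsilon^{2s}t$ and $Y=\epsilon y\in\T$, and the rescaled mean flow
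\[
U^\epsilon(T,Y)=\epsilon\,\bar u_1(t,y).
\]
Note that $\partial_YU^\epsilon=\partial_y\bar u_1=-\bar\xi$ is the shear. Given $S\in\R$ and $k=(j,p)$ with $j\ne0$, let $k_t=(j,p-Sjt)$ and $\Gamma_t=2\int_0^t|k_r|^{2s}dr$. Define a measure $\nu_S$ on $\{j\neq0\}$ by
\begin{equation}\label{eq:nu}
\nu_S(b)=2\sum_{j\neq0}\int_\R|k|^2q(k)\int_0^\infty b(k_t)\,e^{-\Gamma_t}\,dt\,dp,
\end{equation}
and set
\[
m(k)=-\frac{jp}{|k|^4},\qquad \tau(S)=\nu_S(m),\qquad \Psi(S)=\int_0^S\tau(r)\,dr .
\]
Integrals and norms on tori always refer to the normalized Lebesgue measure. We denote by $\|\cdot\|$ the $L^2$ norm, and by $H^\rho$ the Sobolev space of zero-mean functions on $\T$, with homogeneous norm $\|\cdot\|_\rho$. The \emph{free energy} of a profile $v\in H^s$ is
\[
\F(v)=\frac12\|v\|_s^2-a^2\int_\T\Psi(v'),
\]
and $\F=+\infty$ outside $H^s$. Its gradient flow in $L^2$ is the \emph{reduced equation}
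\begin{equation}\label{eq:R}\tag{R}
\partial_TU+(-\partial_Y^2)^sU+a^2\,\partial_Y\big(\tau(\partial_YU)\big)=0 .
\end{equation}

\begin{thm}\label{thm:red}
Let the initial data of \eqref{eq:E} be independent of $W$, with $\epsilon^2\E\|u(0)\|^2$ bounded and $\epsilon^2\E\|\xi(0)\|^2\to0$ as $\epsilon\to0$. Suppose that $U^\epsilon(0)$ converges in probability in $H^{-1}$ to a deterministic $U_0\in L^2$. Then, for every $T_0>0$, $U^\epsilon$ converges in probability in $C([0,T_0],H^{-1})\cap L^2([0,T_0],H^1)$ to the solution of \eqref{eq:R} with datum $U_0$.
\end{thm}

Equation \eqref{eq:R} may have many equilibria, and the state of rest is always one of them. The next theorem tells which ones are seen in the long run. For each $\epsilon$, let $\mu^\epsilon$ be an arbitrary stationary measure of \eqref{eq:E}.

\begin{thm}\label{thm:ldp}
The laws of $U^\epsilon$ under $\mu^\epsilon$ satisfy a large deviation principle in $H^{-1}$ as $\epsilon\to0$, with speed $\epsilon^{-1}$ and good rate function
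\[
\frac{\F-\min\F}{a^2q(0)} .
\]
\end{thm}

Let $P_{\le\kappa}$ be the projection on the modes $|k|\le\kappa$. With expectations under $\mu^\epsilon$, define
\[
\Pi^\epsilon_E(\kappa)=-\delta^{-2}\E\langle P_{\le\kappa}u,u\cdot\nabla u\rangle,
\qquad
\Pi^\epsilon_Z(\kappa)=\delta^{-2}\E\langle P_{\le\kappa}\xi,u\cdot\nabla\xi\rangle .
\]
These are the flux of energy towards large scales and the flux of enstrophy towards small scales, across the wave number $\kappa$. Let $\Phi$ be the standard normal distribution function and $\mathcal G=\Phi'\circ\Phi^{-1}$ the Gaussian isoperimetric function, and put
\[
\sigma_*(Y)=\pi\operatorname{sgn}(Y)\,\mathcal G(|Y|/\pi),\qquad Y\in[-\pi,\pi].
\]
We can now state the main theorem.

\begin{thm}\label{thm:cascade}
Let $\kappa_\epsilon\to0$ with $\kappa_\epsilon/\epsilon\to\infty$.
\begin{itemize}
\item[(i)] Define $a_c\in(0,\infty)$ by $a_c^{-2}=\sup_{v\in H^s\setminus\{0\}}2\|v\|_s^{-2}\int_\T\Psi(v')$. If $a<a_c$, then $\Pi^\epsilon_E(\kappa_\epsilon)\to0$. If $a>a_c$, then $\liminf_{\epsilon\to0}\Pi^\epsilon_E(\kappa_\epsilon)>0$.
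\item[(ii)] There is $C=C(s,q)$ such that, for all $a\ge2$ and $\kappa\ge1$,
\begin{gather*}
\limsup_{\epsilon\to0}\big|\Pi^\epsilon_E(\kappa_\epsilon)-\Ein\big|\le\frac{C}{\log a},\\
\limsup_{\epsilon\to0}\Big|\Pi^\epsilon_Z(\kappa)-\sum_{j\neq0}\int_{|k|\le\kappa}|k|^2q(k)\,dp\Big|\le\frac{C\kappa^2}{\log a}.
\end{gather*}
\item[(iii)] If $s=2$ and $q(j,p)=q(j,-p)$, then under $\mu^\epsilon$
\[
\lim_{a\to\infty}\limsup_{\epsilon\to0}\E\inf_{Y_0\in\T}\Big\|\frac{\partial_YU^\epsilon}{a\sqrt{\Ein}}-\sigma_*(\cdot-Y_0)\Big\|=0 .
\]
\end{itemize}
\end{thm}

Thus, for large $a$, almost all the energy given to the eddies crosses the whole range $\epsilon\ll|k|\ll1$ and is dissipated at the size of the box. The force itself puts only a vanishing fraction of its power into that range. No hypothesis is made on the stationary solutions, and no instability of the state of rest is required.

The limits of the result should be stated plainly. Ordinary viscosity, $s=1$, is excluded. The torus is long, the Reynolds number $\delta$ at the forcing scale tends to zero, and $\epsilon\to0$ is taken before $a\to\infty$. The word cascade refers here to a constant flux across a diverging range of wave numbers, as in \cite{BCPW20}. The transfer is not local in wave number, and we claim no $k^{-5/3}$ spectrum.

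Stochastic model reduction in the spirit of \cite{MTV01} was carried out for fluid equations in \cite{FlPa21,FlPa22,DePa22,DeHo23}. These works start from a system in which large and small scales are already separated, and they obtain transport noise. A closure with stochastic transport that aims at the dual cascade is proposed in \cite{ChMc26}. For the stochastic Navier-Stokes equations, the dual cascade flux laws are proved in \cite{BCPW20} under hypotheses on the dissipation of the stationary solutions; for the $\beta$-plane see \cite{CHS26}. Condensation bounds for a Galerkin system with additional random stirring are obtained in \cite{SzWi26a,SzWi26b}. We have not found in the literature an unconditional statement like \autoref{thm:cascade}.

The formal picture behind \eqref{eq:R} comes from physics. The straining mechanism is discussed in \cite{Kr76}, and the quasilinear theory of jets is developed in \cite{FaIo03,BNT13}. Stresses of the type of $\tau$ are computed in \cite{SrYo14,WoBo17}, and \cite{WoBo17} also reduces steady jets to a Newtonian equation. The law $\tau(S)\approx\Ein/S$ is the closure used to predict condensate profiles in \cite{LBFKL14,WoBo17}, see also \cite{FGS26}. Related gradient flows describe Kolmogorov flow near its instability \cite{Si85} and, with a logarithmic potential, epitaxial growth \cite{LiLi04}.

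Our proof has two main parts. In the first, the enstrophy balance shows that the eddies are close to the solution of a linear equation, whose stress we identify by a Wigner function argument \cite{GMMP97}. The estimates survive any change of measure of relative entropy $O(\epsilon^{-1})$. As in the weak convergence approach \cite{BuDu00}, this gives large deviation bounds for the paths of $U^\epsilon$.

The second part passes from paths to stationary measures. The classical method \cite{FrWe12}, extended to infinite dimensions for instance in \cite{Ma17}, requires finitely many classes of equilibria, which we do not know here. We count transitions between two sets of equilibria, and we combine this with a Morse-Sard argument borrowed from the study of the Mather quotient \cite{So08,FFR09}.

The plan is as follows. \autoref{sec:mot} explains the scaling heuristically, and \autoref{sec:not} collects the properties of $\tau$ and of the reduced equation. We prove \autoref{thm:red} in \autoref{sec:conv}, \autoref{thm:ldp} in \autoref{sec:ldp}, and \autoref{thm:cascade} in \autoref{sec:back}.

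\section{Motivations}\label{sec:mot}

Nothing in this section is used in the proofs. If the large scale vorticity is only transported, by noise or otherwise, its $L^2$ norm is conserved. Such a model cannot build a condensate out of a fluid at rest. In \eqref{eq:E}, on the other hand, the mean flow is driven by the \emph{Reynolds stress} $\overline{\tilde u_1\tilde u_2}$. This is the large scale part of the self-interaction of the eddies, a term that the two-scale system of \cite{FlPa21} leaves out. Its effect involves three time scales.

\subsection{Times of order one: the eddies}
On unit scales of space and time the mean flow looks like a uniform shear $S$. A wave created with wave vector $k$ is tilted to $k_t$, and its enstrophy is damped by the factor $e^{-\Gamma_t}$. Summing over the ages of the waves gives the enstrophy spectrum $\delta^2\nu_S$ and the stress $\delta^2\tau(S)$.

The energy of a wave is its enstrophy divided by $|k_t|^2$. When $|S|$ is large, $|k_t|$ becomes large before the damping acts. The wave then hands its energy to the mean flow, so that $S\tau(S)\approx\Ein$.

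\subsection{Times of order \texorpdfstring{$\epsilon^{-2s}$}{epsilon\textasciicircum(-2s)}: the mean flow}
A mean flow of wave number $\epsilon$ and shear of order one loses energy at the rate $\epsilon^{2s-2}$. The eddies supply energy at the rate $\delta^2$. The choice $\delta=a\epsilon^{s-1}$ makes the two rates comparable. Since $s>1$, it also makes $\delta$ small, so that the eddies interact weakly with each other.

\subsection{Times of order \texorpdfstring{$e^{c/\epsilon}$}{exp(c/epsilon)}: the selection}
If $a^2\tau'(0)<1$, the state of rest is stable for \eqref{eq:R}. When $\tau'(0)\le0$ this holds for every $a$, so \autoref{thm:red} alone cannot give condensation. However, the force leaves on $U^\epsilon$ a space-time white noise of variance $2\epsilon a^2q(0)$. A gradient flow with this noise has the Gibbs weight $\exp(-\F/(\epsilon a^2q(0)))$, which selects the global minimizers of $\F$. These do not depend on the value of $q(0)$.

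\section{Notation and preliminaries}\label{sec:not}

For $f$ on $\T^2_\epsilon$ we write $\|f\|_\rho^2=\sum_k|k|^{2\rho}|f_k|^2$. We set $A=(-\Delta)^s$, and we denote by $\Op(b)$ the Fourier multiplier with symbol $b$. All $L^2$ spaces of states consist of zero-mean functions. We shall often use
\begin{equation}\label{eq:scal}
\|f\|_\rho\le\epsilon^{\rho-\rho'}\|f\|_{\rho'}\ \ (\rho\le\rho'),\qquad
\|U^\epsilon\|_\rho=\epsilon^{1-\rho}\|\bar u\|_\rho,\qquad
\delta^2\epsilon^{-2s}=a^2\epsilon^{-2}.
\end{equation}
The noise is $W=G\beta$, where $\beta$ is a cylindrical Wiener process on $L^2(\T^2_\epsilon)$ and $G=\Op(|k|\sqrt{2\epsilon q})$. By (A1), the operators $G$ and $K\ast G$ have bounded Hilbert-Schmidt norms, and operator norms $O(\sqrt\epsilon)$. Global well posedness of \eqref{eq:E} for $\xi(0)\in L^2$ and existence of stationary measures are standard, as for $s=1$ \cite{KuSh12}.

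Constants hidden in $\lesssim$ do not depend on $\epsilon$. We write $O_\PP(1)$ for random variables that are bounded in probability as $\epsilon\to0$, and $o_\PP(1)$ for those that tend to zero in probability.

\subsection{Properties of the stress}

Let $D(S)=\nu_S(|k|^{2s-2})$. This is the energy dissipated by the eddies in a uniform shear $S$.

\begin{lem}\label{lem:tau}
The function $\tau$ is smooth, and it is bounded together with each of its derivatives. Moreover
\begin{equation}\label{eq:balance}
S\tau(S)=\Ein-D(S),\qquad 0\le D(S)\le C(1+|S|)^{-2/(2s+1)} .
\end{equation}
Consequently $\Psi(S)-\Ein\log(1+|S|)$ has finite limits as $S\to\pm\infty$.
\end{lem}

\begin{proof}
Since $1\le|j|\le|k_t|$, we have $\Gamma_t\ge2t$, $|\partial_S^l\Gamma_t|\le C_lt^l\Gamma_t$ and $|\partial_S^lm(k_t)|\le C_lt^l$. Hence $|\partial_S^l(m(k_t)e^{-\Gamma_t})|\le C_lt^le^{-t}$, which gives the first claim.

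Next, $\frac{d}{dt}|k_t|^{-2}=-2Sm(k_t)$. Integrating by parts,
\[
2S\int_0^\infty m(k_t)e^{-\Gamma_t}dt=|k|^{-2}-2\int_0^\infty|k_t|^{2s-2}e^{-\Gamma_t}dt .
\]
We multiply by $|k|^2q(k)$ and integrate to get the identity in \eqref{eq:balance}.

The subtracted term equals $\int_0^\infty|k_t|^{-2}\dot\Gamma_te^{-\Gamma_t}dt\le1$. The set where $|k_t|\le\rho$ has length at most $2\rho/|S|$, so this term is also at most $\rho^{-2}+4\rho^{2s-1}/|S|$. The choice $\rho=|S|^{1/(2s+1)}$ gives the bound on $D$. Finally, $\tau(S)-\Ein/S=-D(S)/S$ is integrable at $\pm\infty$.
\end{proof}

The same formulas show that $\nu_S(1)$ is bounded in $S$, and that $S\mapsto\nu_S(b)$ is continuous for every bounded continuous $b$.

\subsection{Properties of the reduced equation}

For $v\in H^s$ let $\nabla\F(v)=(-\partial_Y^2)^sv+a^2\partial_Y\tau(v')$, and let $\K=\{\nabla\F=0\}$ be the set of equilibria. Put $\theta=a^2q(0)$ and $\X=C([0,T_0],H^{-1})$. We consider the controlled equation
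\begin{equation}\label{eq:Rg}
\partial_TU+\nabla\F(U)=\sqrt{2\theta}\,g,\qquad g\in L^2([0,T_0],L^2).
\end{equation}
A solution is an element of $\X\cap L^\infty([0,T_0],L^2)\cap L^2([0,T_0],H^s)$ that satisfies \eqref{eq:Rg} in distributions. Its \emph{action} is $\Act(U)=\frac12\int_0^{T_0}\|g\|^2dT$. All other elements of $\X$ have infinite action.

\begin{lem}\label{lem:det}
\begin{itemize}
\item[(i)] We have $\|v\|_{2s}\lesssim1+\|\nabla\F(v)\|$. The map $\nabla\F:H^{2s}\to L^2$ is smooth and bounded on bounded sets. If $\|\nabla\F(v_n)\|\to0$, a subsequence of $v_n$ converges in $H^s$ to a point of $\K$. In particular $\K$ is compact in $H^s$.
\item[(ii)] For each $U(0)\in L^2$, equation \eqref{eq:Rg} has a unique solution. For fixed $g$, the map $U(0)\mapsto U\in\X$ is continuous on bounded subsets of $L^2$ with the $H^{-1}$ topology.
\item[(iii)] Let $0<T_1<T_2$, or let $T_1=0$ and $U(0)\in H^s$. The action of a solution on $[T_1,T_2]$ equals
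\begin{equation}\label{eq:action}
\frac1{4\theta}\int_{T_1}^{T_2}\big(\|\partial_TU\|^2+\|\nabla\F(U)\|^2\big)dT+\frac{\F(U(T_2))-\F(U(T_1))}{2\theta}.
\end{equation}
\item[(iv)] If $\|U(0)\|+\Act(U)\le M$, then $\int_{1/2}^{T_0}(\|\partial_TU\|^2+\|\nabla\F(U)\|^2)dT\le C_M$, where $C_M$ does not depend on $T_0\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:balance},
\begin{equation}\label{eq:virial}
\langle\nabla\F(v),v\rangle=\|v\|_s^2-a^2\Ein+a^2\int_\T D(v'),
\end{equation}
so $\|v\|_s\lesssim1+\|\nabla\F(v)\|$. As $\tau$ is Lipschitz, $\|v\|_{2s+\rho-1}\lesssim\|\nabla\F(v)\|+\|v\|_{1+\rho}$ for $\rho\in[0,1]$. Each use of this inequality gains $2s-2$ derivatives, and finitely many steps give the bound in (i). The map $v\mapsto\tau(v')$ is smooth and bounded on bounded sets from $H^2$ to $W^{1,2}(\T)$. The rest of (i) follows by compact embedding.

By interpolation, the second variation of $\F$ in a direction $w$ is at least $\frac12\|w\|_s^2-\lambda\|w\|^2$ for some $\lambda$. This gives uniqueness. By \eqref{eq:virial}, Galerkin approximations, and solutions with bounded data, are bounded in $L^\infty L^2\cap L^2H^s$, with time derivative bounded in $L^2H^{-s}$. They are therefore precompact in $\X\cap L^2H^1$, and (ii) follows.

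The functional $\F+\frac\lambda2\|\cdot\|^2$ is convex and lower semicontinuous on $L^2$. By \cite[Th\'eor\`eme 3.6]{Br73}, on the intervals in (iii) we have $\partial_TU\in L^2L^2$, and $\F(U)$ is absolutely continuous with derivative $\langle\nabla\F(U),\partial_TU\rangle$. Expanding the square gives \eqref{eq:action}.

For (iv), the energy estimate provides $T_1\in(0,1/2)$ with $\F(U(T_1))\le C_M$. We apply \eqref{eq:action} and use that $\F$ is bounded below.
\end{proof}

\section{Convergence of the mean flow}\label{sec:conv}

In view of the large deviations, we prove \autoref{thm:red} for a controlled version of \eqref{eq:E}:
\begin{equation}\label{eq:Eh}
d\xi+u\cdot\nabla\xi\,dt+A\xi\,dt=\delta\,G(d\beta+h\,dt),\qquad 0\le t\le t_\epsilon:=T_0\epsilon^{-2s}.
\end{equation}
Here $h=h^\epsilon$ is a progressively measurable process in $L^2(\T^2_\epsilon)$, and the probability space may depend on $\epsilon$. We denote integrals in slow time by $\av{X}=\epsilon^{2s}\int_0^{t_\epsilon}X_t\,dt$.

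\begin{definition}
A family of solutions of \eqref{eq:Eh} is \emph{admissible} if
\begin{equation}\label{eq:adm}
\E\Big[\epsilon^2\|u(0)\|^2+\epsilon\int_0^{t_\epsilon}\|h\|^2dt\Big]\lesssim1
\end{equation}
and $\epsilon^2\E\|\xi(0)\|^2\to0$ as $\epsilon\to0$.
\end{definition}

\begin{prop}\label{prop:conv}
For an admissible family, the laws of $U^\epsilon$ are tight in $\X\cap L^2([0,T_0],H^1)$ as $\epsilon\to0$. If $U^\epsilon\to U$ in law along a sequence, then along that sequence
\[
\E\,\Act(U)\le\liminf\frac\epsilon2\,\E\int_0^{t_\epsilon}\|h\|^2dt .
\]
Moreover, to every deterministic $g\in L^2([0,T_0],L^2)$ there corresponds a deterministic control $h$, with $\epsilon\int\|h\|^2dt=\int\|g\|^2dT$, for which every such limit solves \eqref{eq:Rg}.
\end{prop}

\autoref{thm:red} is the case $g=0$, by the uniqueness in \autoref{lem:det}.

\subsection{A priori estimates}

\begin{lem}\label{lem:energy}
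Assume only \eqref{eq:adm}. Then
\[
\E\sup_{t\le t_\epsilon}\|u\|^2\lesssim\epsilon^{-2},\qquad \E\av{\|u\|_s^2}\lesssim\delta^2,\qquad \E\|\xi(t_\epsilon)\|^2\lesssim\epsilon^{-1}.
\]
\end{lem}

\begin{proof}
By It\^o's formula,
\[
d\|u\|^2+2\|u\|_s^2dt\le C\delta^2dt+C\delta\sqrt\epsilon\,\|u\|\|h\|dt+dM,\qquad d\langle M\rangle\lesssim\delta^2\epsilon\|u\|^2dt .
\]
By \eqref{eq:scal}, the control term is at most $\|u\|_s^2+C\epsilon^{-1}\|h\|^2$, and $\delta^2t_\epsilon\lesssim\epsilon^{-2}$. Also $\langle M\rangle_{t_\epsilon}\lesssim\epsilon^{-1}\sup_t\|u\|^2$. The first two bounds follow from the Burkholder-Davis-Gundy inequality, after localization.

The second bound and \eqref{eq:scal} give $\E\int_0^{t_\epsilon}\|\xi\|^2dt\lesssim t_\epsilon$. Apply It\^o's formula to $\|\xi\|^2$ on $[t,t_\epsilon]$, and average over $t\in[(1-\epsilon)t_\epsilon,t_\epsilon]$:
\[
\E\|\xi(t_\epsilon)\|^2\lesssim\frac1{\epsilon t_\epsilon}\E\int_0^{t_\epsilon}\|\xi\|^2dt+\delta^2\epsilon t_\epsilon+\delta\sqrt\epsilon\,\E\int_0^{t_\epsilon}\|\xi\|\|h\|dt .
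\]
Each of the three terms is $O(\epsilon^{-1})$.
\end{proof}

\subsection{Linearization of the eddies}

For the rest of this section the family is admissible. Fix $\kappa\in(0,1)$, and let $Z$ solve the linear equation
\begin{equation}\label{eq:Z}
dZ+\bar u_1\partial_xZ\,dt+AZ\,dt=(1-P_{\le\kappa})G\,d\beta,\qquad Z(0)=0,
\end{equation}
in which $\bar u_1$ is the true mean flow. The part $z=\tilde Z$ does not depend on $\kappa$, and $\bar Z$ is an Ornstein-Uhlenbeck process. By It\^o's formula, $\E\av{\|Z\|_s^2}\lesssim1$. We also need local bounds. Let
\[
N(t,y)^2=\int_y^{y+1}\!\int_\T\big(z^2+\bar Z^2\big)(t,x,y')\,dx\,dy',\qquad N_*=\sup_{t\le t_\epsilon}\sup_yN(t,y).
\]

\begin{lem}\label{lem:local}
Every moment of $\sup_{t'\in[t,t+1]\cap[0,t_\epsilon]}N(t',y)$ is bounded uniformly in $t$, $y$ and $\epsilon$. Hence $\epsilon^\alpha N_*=o_\PP(1)$ for every $\alpha>0$.
\end{lem}

\begin{proof}
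The Gaussian fields $\bar Z$ and $A\bar Z$, and the unit increments of the noise, have bounded pointwise variance. The bound for $\bar Z$ then follows from its equation.

We regard $z$ as a periodic function on $\T\times\R$. For $j\ne0$, the symbol $(j^2+p^2)^s$ is holomorphic in $|\operatorname{Im}p|<1$. For a small $\vartheta>0$, its real part is at least $1/2$ on $|\operatorname{Im}p|\le\vartheta$. Let $X_\pm$ be the space of functions in $L^2(\T\times\R,e^{\pm2\vartheta y}dxdy)$ with zero average in $x$. In both spaces $\langle Af,f\rangle\ge\frac12\|f\|^2$, and $\bar u_1\partial_x$ is skew-symmetric.

On each Fourier mode in $x$, equation \eqref{eq:Z} is a bounded perturbation of a convolution semigroup. It is therefore well posed in $X_+\cap X_-$ and in $X_++X_-$, and the latter space contains the periodic functions. Hence $z=\sum_{l\in\Z}z^l$, where $z^l$ solves the equation of $z$ with the noise multiplied by $\mathbf 1_{[l,l+1)}(y)$.

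Let $e_l$ be the squared $L^2$ norm of $e^{\pm\vartheta(y-l)}z^l$. By It\^o's formula, $de_l\le(C-e_l)dt+dM$ with $d\langle M\rangle\le Ce_l\,dt$. So all moments of the supremum of $e_l$ over a unit time interval are bounded. We sum over $l$ with the weights $e^{-\vartheta|y-l|}$ to obtain the first claim. The second follows by a union bound over $O(\epsilon^{-2s-1})$ cells.
\end{proof}

The next lemma is the key estimate. The nonlinearity conserves enstrophy, and $\delta Z$ already dissipates almost all the enstrophy that is injected. Very little is left for the difference.

\begin{lem}\label{lem:QL}
Let $\zeta=\xi-\delta Z$. Then $\delta^{-2}\av{\|\zeta\|_s^2}\le C\kappa^3+o_\PP(1)$, with $C$ independent of $\kappa$. In particular $\av{\|\delta^{-1}\tilde\xi-z\|^2}=o_\PP(1)$.
\end{lem}

\begin{proof}
The difference solves
\[
d\zeta+u\cdot\nabla\zeta\,dt+\delta\,\tilde u\cdot\nabla Z\,dt+A\zeta\,dt=\delta P_{\le\kappa}G\,d\beta+\delta Gh\,dt .
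\]
Put $X^2=\delta^{-2}\av{\|\zeta\|_s^2}$. The squared Hilbert-Schmidt norm of $P_{\le\kappa}G$ is $O(\kappa^3)$. By It\^o's formula for $\|\zeta\|^2$,
\begin{equation}\label{eq:QL}
2X^2\le\frac{\epsilon^2}{a^2}\|\xi(0)\|^2+C\kappa^3+\frac2\delta\av{\|\tilde uZ\|\|\zeta\|_1}+\frac{C\sqrt\epsilon}{\delta}\av{\|h\|\|\zeta\|_1}+M .
\end{equation}
The first term on the right is $o_\PP(1)$. Since $P_{\le\kappa}\zeta=P_{\le\kappa}\xi$, the martingale term $M$ has variance $\lesssim\delta^{-2}\epsilon^{2s+1}\E\av{\|\xi\|^2}\lesssim\epsilon^3$.

Let $\alpha=\min(s-1,1)$. For $|k|\ge\epsilon$ we have $|k|^2\le|k|^{2s}+\epsilon^{-(2s-4)_+}|k|^{2s-2}$. Also $\E\av{\|\zeta\|_{s-1}^2}\lesssim\delta^2$, by \autoref{lem:energy} and the bound on $Z$. Therefore
\[
\av{\|\zeta\|_1^2}^{1/2}\lesssim\epsilon^\alpha\big(X+O_\PP(1)\big).
\]
Since $s>1$, the Sobolev embedding on unit cells gives $\|\tilde uZ\|\lesssim N_*\|\tilde u\|_s$. By \autoref{lem:energy}, the third term in \eqref{eq:QL} is then at most $\epsilon^\alpha N_*O_\PP(1)(1+X)$. By \eqref{eq:adm}, the fourth is at most $\delta^{-1}\epsilon^{s+\alpha}O_\PP(1)(1+X)$.

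With \autoref{lem:local} we obtain $2X^2\le C\kappa^3+o_\PP(1)(1+X)$, which gives the first claim. The second follows by letting $\kappa\to0$, because $\tilde\zeta=\tilde\xi-\delta z$ does not depend on $\kappa$.
\end{proof}

\subsection{Averaging of the Reynolds stress}

In slow variables, let $S^\epsilon=\partial_YU^\epsilon$ and $R^\epsilon=\delta^{-2}\overline{\tilde u_1\tilde u_2}$. Let also $u^z=K\ast z$ and $R^z=\overline{u^z_1u^z_2}$. We average the velocity form of \eqref{eq:Eh} in $x$. For the Fourier coefficients in $Y$, $n\in\Z\setminus\{0\}$, this gives the exact equation
\begin{equation}\label{eq:mean}
dU^\epsilon_n+|n|^{2s}U^\epsilon_n\,dT+ia^2nR^\epsilon_n\,dT=a\sqrt{2q(0,\epsilon n)}\,\big(g^\epsilon_n\,dT+\sqrt\epsilon\,dB^n\big).
\end{equation}
Here $B^n$ is a complex Brownian motion in slow time, and
\begin{equation}\label{eq:g}
g^\epsilon_n(T)=i\operatorname{sgn}(n)\,\epsilon^{1/2-s}h_{(0,\epsilon n)}(t),\qquad\int_0^{T_0}\|g^\epsilon\|^2dT=\epsilon\int_0^{t_\epsilon}\|\bar h\|^2dt .
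\end{equation}

\begin{lem}\label{lem:tight}
We have $R^\epsilon-R^z\to0$ in probability in $L^1([0,T_0]\times\T)$. The laws of $U^\epsilon$ are tight in $\X\cap L^2([0,T_0],H^1)$.
\end{lem}

\begin{proof}
The first claim follows from \autoref{lem:QL}. By \autoref{lem:local}, $R^z$ is bounded in probability in $L^2([0,T_0],L^1(\T))$. Hence \eqref{eq:mean} shows that each $U^\epsilon_n$ is tight in $C([0,T_0])$. By \autoref{lem:energy} and \eqref{eq:scal}, $U^\epsilon$ is bounded in probability in $L^\infty L^2\cap L^2H^s$. This controls the high modes in both norms.
\end{proof}

\begin{lem}\label{lem:wigner}
Let $b$ be continuous on $\{j\ne0\}$ and vanish at infinity. Let $\phi(T,Y)=\psi(T)e^{inY}$, with $\psi$ continuous and $n\in\Z$. Then
\[
\av{\langle\phi\Op(b)z,z\rangle}=\int_0^{T_0}\!\!\int_\T\phi\,\nu_{S^\epsilon}(b)+o_\PP(1).
\]
\end{lem}

\begin{proof}
Both $\sup_t\E\|z\|^2$ and $\sup_S\nu_S(1)$ are finite, uniformly in $\epsilon$. So we may assume that $\psi\in C_c^\infty(0,T_0)$ and that $b=b(p)\in C_c^\infty(\R)$ is carried by a single $j\ne0$. Let $z_j(t,y)$ be the $j$-th Fourier coefficient of $z$ in $x$, and set
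\[
C^\epsilon(T,Y,r)=z_j(t,y-r)\,z_j(t,y)^*,\qquad C^\epsilon[b]=\int_\R\check b(r)\,C^\epsilon\,dr=(\Op(b)z_j)\,z_j^* .
\]
The star denotes complex conjugation, and $\check b$ is the kernel of $\Op(b)$. By \autoref{lem:local}, $C^\epsilon$ is bounded in probability in the Hilbert space
\[
\mathcal H=L^2\big([0,T_0]\times\T\times\R,\ (1+r^2)^{-1}dT\,dY\,dr\big).
\]

\emph{Step 1.} We apply It\^o's formula to $\langle\phi\Op(b)z_j,z_j\rangle$ and multiply by $\epsilon^{2s}$. The martingale and the term with $\psi'$ are $o_\PP(1)$. Multiplication by $\phi$ shifts $p$ by $\epsilon n$. So the dissipation contributes $-2\iint\phi\,C^\epsilon[|k|^{2s}b]+o_\PP(1)$. The It\^o correction is a Riemann sum, converging to $2\int|k|^2qb\,dp\,\iint\phi$. The transport term is
\[
-ij\iint\phi\int_\R\check b(r)\big(\bar u_1(y-r)-\bar u_1(y)\big)C^\epsilon\,dr .
\]
With $\alpha=\min(s-1,1)$, \autoref{lem:energy} and \eqref{eq:scal} give
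\[
\|\bar u_1(\cdot-r)-\bar u_1+r\partial_y\bar u_1\|\lesssim|r|^{1+\alpha}\|u\|_{1+\alpha},\qquad\E\av{\|u\|_{1+\alpha}^2}\lesssim\epsilon^{2\alpha}.
\]
By the Cauchy-Schwarz inequality in $\mathcal H$, we may replace the increment of $\bar u_1$ by $-rS^\epsilon$. The kernel of $\Op(b')$ is $-ir\check b$, so we arrive at
\begin{equation}\label{eq:wig}
L_{\phi,b}(S^\epsilon,C^\epsilon)=o_\PP(1),
\end{equation}
where
\[
L_{\phi,b}(S,C)=\iint\phi\,\Big(jS\,C[b']+2C[|k|^{2s}b]-2\int_\R|k|^2qb\,dp\Big).
\]

\emph{Step 2.} Let $S\in L^2([0,T_0]\times\T)$ and $C\in\mathcal H$ satisfy $L_{\phi,b}(S,C)=0$ for all $\phi$ and $b$ as above. For a.e. $(T,Y)$, the tempered distribution $\nu:b\mapsto C[b]$ then solves
\[
-jS\,\partial_p\nu+2|k|^{2s}\nu=2|k|^2q .
\]
By \eqref{eq:nu}, the restriction of $\nu_S$ to the line $j$ is a solution. It is the only tempered one. This is clear if $S=0$. If $S\ne0$, the homogeneous solutions are the multiples of $\exp\big(\frac2{jS}\int_0^p(j^2+r^2)^sdr\big)$, which is not tempered. Therefore $C[b]=\nu_S(b)$ a.e.

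\emph{Step 3.} By \autoref{lem:tight}, outside an event of arbitrarily small probability $(S^\epsilon,C^\epsilon)$ lies in the product of a compact subset of $L^2$ and a closed ball of $\mathcal H$. This product is compact when the ball carries the weak topology. The functionals $L_{\phi,b}$ are continuous on it, and so is $\iint\phi\,(C[b]-\nu_S(b))$.

By Step 2, the last functional vanishes on the common zero set of the $L_{\phi,b}$. By compactness, it is as small as we wish once finitely many of them are small enough. The lemma follows from \eqref{eq:wig}.
\end{proof}

\subsection{Proof of \autoref{prop:conv}}

\begin{proof}
Tightness is given by \autoref{lem:tight}. The components of $u^z$ are obtained from $z$ through the symbols $ip/|k|^2$ and $-ij/|k|^2$, which are bounded and Lipschitz on $\{j\ne0\}$. Hence
\[
\int_\T\phi R^z=\langle\phi\Op(m)z,z\rangle+O(\epsilon)\|z\|^2 .
\]
By \autoref{lem:tight} and \autoref{lem:wigner}, $\iint\phi\,(R^\epsilon-\tau(S^\epsilon))=o_\PP(1)$.

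By \eqref{eq:g}, the laws of $g^\epsilon$ are tight in $H^{-1}((0,T_0)\times\T)$. Let $(U,g)$ be a joint limit in law. As $\tau$ is Lipschitz and $q$ is continuous, we can pass to the limit in \eqref{eq:mean}, and we obtain \eqref{eq:Rg}. The bound on the action follows from \eqref{eq:g} by lower semicontinuity. For the last statement, take $h$ independent of $x$ and determined by $g^\epsilon=g$ in \eqref{eq:g}.
\end{proof}

\section{Large deviations of the stationary measures}\label{sec:ldp}

\begin{lem}\label{lem:exp}
There are $c,C>0$ such that $\int e^{c\epsilon\|u\|^2}d\mu^\epsilon\le e^{C/\epsilon}$.
\end{lem}

\begin{proof}
Let $\Theta=e^{c\epsilon\|u\|^2}$ with $c$ small, and let $\mathcal L$ be the generator of \eqref{eq:E}. By \eqref{eq:scal},
\[
\mathcal L\Theta\le c\epsilon\Theta\big(-2\|u\|_s^2+C\delta^2+Cc\delta^2\epsilon^2\|u\|^2\big)\le c\epsilon^{2s-1}\Theta\big(C-\epsilon^2\|u\|^2\big).
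\]
Distinguishing whether or not $\epsilon^2\|u\|^2\ge C+1$, we get $\mathcal L\Theta\le c\epsilon^{2s-1}(e^{C'/\epsilon}-\Theta)$. Thus $\limsup_{t\to\infty}\E\,\Theta(u(t))\le e^{C'/\epsilon}$ for every deterministic initial datum. Apply stationarity to $\min(\Theta,M)$ and let $M\to\infty$.
\end{proof}

Let $\rho^\epsilon$ be the law of $U^\epsilon$ under $\mu^\epsilon$. By \autoref{lem:exp}, $\rho^\epsilon(\|v\|>M)\le e^{(C-cM^2)/\epsilon}$, so these laws are exponentially tight in $H^{-1}$. Every sequence $\epsilon\to0$ therefore has a subsequence along which they satisfy a large deviation principle with some good rate function $I$ \cite[Lemma 4.1.23]{DeZe98}. Moreover $I(v)\ge c\|v\|^2-C$.

We work along such a subsequence for the rest of the section. It is enough to prove that $I=(\F-\min\F)/\theta$.

\subsection{Bounds on paths}

Let $\PP$ be the joint law of an initial datum with law $\mu^\epsilon$, given at slow time $-1$, and of an independent $\beta$. Under $\PP$ the solution is stationary. For $U\in\X$ set $\I(U)=I(U(0))+\Act(U)$.

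\begin{lem}\label{lem:path}
For closed $\mathcal C\subset\X$ and open $\mathcal O\subset\X$,
\[
\limsup\epsilon\log\PP(U^\epsilon\in\mathcal C)\le-\inf_{\mathcal C}\I,\qquad
\liminf\epsilon\log\PP(U^\epsilon\in\mathcal O)\ge-\inf_{\mathcal O}\I .
\]
\end{lem}

\begin{proof}
Let $\QQ=\QQ^\epsilon$ have relative entropy $H(\QQ|\PP)\lesssim\epsilon^{-1}$. We use the entropic form of Girsanov's theorem \cite{Fo85}. It provides a progressively measurable $h$ such that $\beta-\int h\,dt$ is a cylindrical Wiener process under $\QQ$, and
\begin{equation}\label{eq:follmer}
H(\QQ|\PP)\ge H_t(\QQ|\PP)+\frac12\E_\QQ\int_t^{t_\epsilon}\|h\|^2dt' ,
\end{equation}
where $H_t$ is the relative entropy on the events up to time $t$.

By \autoref{lem:exp} and the entropy inequality, $c\epsilon\,\E_\QQ\|u(t)\|^2\le H(\QQ|\PP)+C/\epsilon$ at each time. We can thus apply \autoref{lem:energy} on the slow interval $[-1,0]$, and we get $\E_\QQ\|\xi(0)\|^2\lesssim\epsilon^{-1}$. So under $\QQ$ the solutions form an admissible family on $[0,T_0]$.

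\emph{Upper bound.} We may assume that $-\epsilon\log\PP(U^\epsilon\in\mathcal C)\to\ell<\infty$ along a further subsequence. Take $\QQ=\PP(\,\cdot\,|U^\epsilon\in\mathcal C)$, so that $\epsilon H(\QQ|\PP)\to\ell$. Let $U$ be a limit in law under $\QQ$; it lies in $\mathcal C$ a.s. For every bounded continuous $f\le I$,
\[
\epsilon H_0(\QQ|\PP)\ge\E_\QQ f(U^\epsilon(0))-\epsilon\log\int e^{f/\epsilon}d\rho^\epsilon .
\]
By Varadhan's lemma, the subtracted term tends to $\sup(f-I)\le0$. Letting $f\uparrow I$, and using \eqref{eq:follmer} and \autoref{prop:conv}, we get $\ell\ge\E\,\I(U)\ge\inf_{\mathcal C}\I$.

\emph{Lower bound.} Let $U_*\in\mathcal O$ have $\I(U_*)<\infty$ and control $g$. To define $\QQ$, condition $\PP$ on $\|U^\epsilon(0)-U_*(0)\|_{-1}<r$, and after time $0$ add to $\beta$ the drift $h$ that corresponds to $g$. Then $\limsup\epsilon H(\QQ|\PP)\le\I(U_*)$.

Every limit in law $U$ solves \eqref{eq:Rg}, with $\|U(0)-U_*(0)\|_{-1}\le r$ and with $\E\|U(0)\|^2$ bounded independently of $r$. By \autoref{lem:det}(ii), $\liminf_\epsilon\QQ(U^\epsilon\in\mathcal O)$ tends to $1$ as $r\to0$. We conclude with the inequality $-\log\PP(B)\le(H(\QQ|\PP)+\log2)/\QQ(B)$.
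\end{proof}

\subsection{The quasipotential}

Let $V(v,w)$ be the infimum of the action over all paths from $v$ to $w$, of any duration. Apply the lower bound of \autoref{lem:path} to the paths ending in a small ball around $w$. By stationarity and the lower semicontinuity of $I$,
\begin{equation}\label{eq:IV}
I(w)\le I(v)+V(v,w).
\end{equation}
Reversing time in \eqref{eq:action} gives, for $v,w\in H^s$,
\begin{equation}\label{eq:rev}
\F(v)/\theta+V(v,w)=\F(w)/\theta+V(w,v).
\end{equation}
Hence the function $J=I-\F/\theta$ on $H^s$ satisfies
\begin{equation}\label{eq:JV}
J(w)\le J(v)+V(w,v).
\end{equation}

Let $\gamma:[0,1]\to H^{2s}$ be a $C^1$ curve. Running it in time $T$ and optimizing over $T$, we find
\begin{equation}\label{eq:curve}
V(\gamma(0),\gamma(1))\le\theta^{-1}\sup\|\gamma'\|\,\sup\|\nabla\F(\gamma)\| .
\end{equation}
The function $I$ vanishes somewhere, and every solution of \eqref{eq:R} enters $H^{2s}$. So $I$ is finite on $H^{2s}$. Taking segments in \eqref{eq:curve}, we get
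\begin{equation}\label{eq:lip}
V(v,w)+|I(v)-I(w)|+|J(v)-J(w)|\le C_M\|v-w\|
\end{equation}
whenever $\|v\|_{2s},\|w\|_{2s}\le M$. In particular $J(\K)$ is compact. The next two lemmas show that it is a single point.

\begin{lem}\label{lem:interval}
The set $J(\K)$ is an interval.
\end{lem}

\begin{proof}
Otherwise $\K$ splits into two non-empty compact sets $\K_1$ and $\K_2$, with $\eta=\min_{\K_2}J-\max_{\K_1}J>0$. Let
\[
c_*=\inf\{I(v)+V(v,w):v\in\K_1,\ w\in\K_2\}<\infty .
\]
For $v\in\K_1$ and $w\in\K_2$, identity \eqref{eq:rev} gives
\begin{equation}\label{eq:gap}
I(w)+V(w,v)=I(v)+V(v,w)+J(w)-J(v)\ge c_*+\eta .
\end{equation}
We show that this is incompatible with stationarity.

Let $r\in(0,1)$ be less than half the $H^{-1}$ distance between $\K_1$ and $\K_2$. We say that window $n$ of a path has \emph{type} $i$ if, during $[n,n+1]$, the path stays at $H^{-1}$ distance less than $r$ from $\K_i$. Let $p_{12}$ be the probability that window $0$ of $U^\epsilon$ has type $1$, and that the next window having a type exists and has type $2$. Define $p_{21}$ likewise.

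The two kinds of transition alternate. So their numbers starting in the first $n$ windows differ by at most one. Taking expectations, dividing by $n$ and letting $n\to\infty$, we get $p_{12}=p_{21}$.

The probability that window $0$ has type $1$ and window $n$ has type $2$ is at most $np_{12}$. A path from $\K_1$ to $\K_2$ can be extended by constant pieces at no cost. Hence \autoref{lem:path} gives
\begin{equation}\label{eq:p21}
\liminf\epsilon\log p_{21}=\liminf\epsilon\log p_{12}\ge-c_* .
\end{equation}

Now consider a path on $[0,n_0+1]$ with $\I\le c_*+1$. By \autoref{lem:det}(iv), the integral of $\|\partial_TU\|^2+\|\nabla\F(U)\|^2$ is at most $C/n_0$ on one of the windows $1,\dots,n_0$. By \autoref{lem:det}(i), that window has a type if $n_0=n_0(r)$ is large. The paths for which none of these windows has a type form a closed set, whose probability is therefore at most $e^{-(c_*+1-o(1))/\epsilon}$.

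In view of \eqref{eq:p21}, there is $n\in\{1,\dots,n_0\}$ such that the event that window $0$ has type $2$ and window $n$ has type $1$ satisfies $\limsup\epsilon\log\PP\ge-c_*$. By \autoref{lem:path}, its closure contains a path $U$ with $\I(U)\le c_*+r$.

By \autoref{lem:det}(i) and (iv), there are $T'\in(1/2,1)$ and $T''\in(n,n+1)$ at which $\|U\|_{2s}$ is bounded independently of $r$. By interpolation, $U(T')$ and $U(T'')$ lie within $C\sqrt r$ in $L^2$ of some $w\in\K_2$ and some $v\in\K_1$, respectively. Then \eqref{eq:IV} and \eqref{eq:lip} give $I(w)+V(w,v)\le c_*+C\sqrt r$. For small $r$ this contradicts \eqref{eq:gap}.
\end{proof}

We shall use Norton's version of the Morse vanishing lemma \cite{No86}, as stated in \cite[Section 2.4]{FFR09}.

\begin{lem}[Morse, Norton]\label{lem:morse}
Let $\Sigma\subset\R^d$ and $l\in\mathbb N$. Then $\Sigma$ is a countable union of sets $\Sigma_i$, each contained in a $C^1$ embedded compact disc $B_i$ of dimension at most $d$, with the following property. If $f\in C^\infty(\R^d)$ vanishes on $\Sigma$, there are constants $M_i$ such that $|f(\lambda')|\le M_i|\lambda-\lambda'|^l$ for all $\lambda\in\Sigma_i$ and $\lambda'\in B_i$.
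\end{lem}

\begin{lem}\label{lem:null}
The set $J(\K)$ has Lebesgue measure zero.
\end{lem}

\begin{proof}
We first reduce to finite dimensions. Let $P$ be the projection on the modes $|n|\le n_1$, where $n_1^{2s-2}\ge2a^2\sup|\tau'|$. Identify its range with $\R^d$. For each $\lambda\in\R^d$, the functional $\F$ is uniformly convex on $\lambda+(1-P)H^s$. So this affine space contains exactly one point $\Lambda(\lambda)$ at which $(1-P)\nabla\F=0$.

By \autoref{lem:det}(i), $\Lambda(\lambda)\in H^{2s}$. The derivative of $(1-P)\nabla\F$, as a map from $(1-P)H^{2s}$ to $(1-P)L^2$, is an injective compact perturbation of $(-\partial_Y^2)^s$. Hence it is invertible. By the implicit function theorem, $\Lambda:\R^d\to H^{2s}$ is smooth.

The function $f=\|\nabla\F\circ\Lambda\|^2$ is therefore smooth, and $\K=\Lambda(\Sigma)$ with $\Sigma=\{f=0\}$. Apply \autoref{lem:morse} with $l=2d$. Two points $\lambda,\lambda'\in\Sigma_i$ are joined in $B_i$ by a curve of speed at most $C_i|\lambda-\lambda'|$. Using its image under $\Lambda$ in \eqref{eq:curve} and \eqref{eq:JV}, we obtain
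\[
|J(\Lambda(\lambda))-J(\Lambda(\lambda'))|\le C_i|\lambda-\lambda'|^{d+1}.
\]
Cover $\Sigma_i$ by $O(r^{-d})$ cubes of side $r$. Then $J(\Lambda(\Sigma_i))$ has outer measure $O(r)$, and $r$ is arbitrary.
\end{proof}

\subsection{Proof of \autoref{thm:ldp}}

\begin{proof}
By \autoref{lem:interval} and \autoref{lem:null}, $J$ equals a constant $J_0$ on $\K$. By \autoref{lem:det}(i) and \eqref{eq:lip},
\begin{equation}\label{eq:J0}
\|\nabla\F(v_n)\|\to0\quad\text{implies}\quad J(v_n)\to J_0 .
\end{equation}

Let $w\in H^s$. By \autoref{lem:det}(iv), the solution of \eqref{eq:R} starting from $w$ passes through points $v_n$ as in \eqref{eq:J0}. Since $V(w,v_n)=0$, inequality \eqref{eq:JV} gives $I(w)\le J_0+\F(w)/\theta$.

Conversely, let $w\in H^{-1}$ with $I(w)<\infty$. By stationarity and the upper bound of \autoref{lem:path}, there is a path on $[0,n]$ with $\I\le I(w)+1/n$ whose endpoint $w_n$ satisfies $\|w_n-w\|_{-1}\le1/n$. By \autoref{lem:det}(iv), it passes through a point $v_n$ with $\|\nabla\F(v_n)\|^2\le C/n$. From \eqref{eq:IV} and \eqref{eq:rev},
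\[
I(w)+1/n\ge I(v_n)+V(v_n,w_n)\ge J(v_n)+\F(w_n)/\theta .
\]
Since $\F$ is lower semicontinuous on $H^{-1}$, we get $I(w)\ge J_0+\F(w)/\theta$.

Thus $I=J_0+\F/\theta$ everywhere, and $\min I=0$ determines $J_0$. The result does not depend on the subsequence, so the theorem is proved.
\end{proof}

\section{Back to the inverse cascade}\label{sec:back}

Let $\mathcal M_a\subset\K$ be the set of minimizers of $\F$. It is non-empty and compact in $H^s$. In this section the constants $C$ do not depend on $a$.

\subsection{The minimizers}

By \eqref{eq:virial}, every $v\in\mathcal M_a$ satisfies
\begin{equation}\label{eq:split}
a^{-2}\|v\|_s^2+\int_\T D(v')=\Ein .
\end{equation}

\begin{lem}\label{lem:min}
For $a\ge2$ and $v\in\mathcal M_a$,
\[
\int_\T\log\frac{1+|v'|}a\ge-C,\qquad\int_\T D(v')\le\frac C{\log a}.
\]
\end{lem}

\begin{proof}
By \autoref{lem:tau}, $|\Psi(S)-\Ein\log(1+|S|)|\le C$. Therefore
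\[
-a^2\int_\T\Psi(v')\le\F(v)\le\F(a\sin Y)\le-a^2\Ein\log a+Ca^2,
\]
which gives the first bound.

By \eqref{eq:split}, $\|v'\|\le a\sqrt{\Ein}$. So the positive part of $\log\frac{1+|v'|}a$ has bounded integral, and then so does the negative part. Consequently the set $\{|v'|\le\sqrt a\}$ has measure at most $C/\log a$. The second bound follows from \eqref{eq:balance}.
\end{proof}

\begin{lem}\label{lem:profile}
Let $s=2$ and $q(j,p)=q(j,-p)$. Let $v_a\in\mathcal M_a$ and $\sigma_a=v_a'/(a\sqrt{\Ein})$. As $a\to\infty$, the uniform distance from $\sigma_a$ to the set of translates of $\sigma_*$ tends to zero.
\end{lem}

\begin{proof}
By \eqref{eq:split}, $\|\sigma_a'\|\le1$. It therefore suffices to identify a uniform limit $\sigma$ along a subsequence. This limit has zero mean. By \autoref{lem:min} and Fatou's lemma, $\sigma\ne0$ a.e.

The symmetry of $q$ makes $\Psi$ even. By \autoref{lem:tau}, there are constants $c_a$ such that
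\[
\Psi_a(r):=\Ein^{-1}\Psi\big(a\sqrt{\Ein}\,r\big)-c_a\longrightarrow\log|r|\qquad\text{in }C^1_{\mathrm{loc}}(\R\setminus\{0\}).
\]
The Euler-Lagrange equation and its first integral read
\begin{equation}\label{eq:EL}
\sigma_a''+\Psi_a'(\sigma_a)=\lambda_a,\qquad\tfrac12(\sigma_a')^2+\Psi_a(\sigma_a)-\lambda_a\sigma_a=H_a,
\end{equation}
with constants $\lambda_a$ and $H_a$.

For large $a$, $\sigma_a$ is not constant. Its minimal period is $2\pi$. Indeed, if it were $2\pi/n$ with $n\ge2$, then $\sigma_a(\cdot/n)$ would have the same distribution and a smaller Dirichlet integral. As a periodic solution of \eqref{eq:EL}, $\sigma_a$ is thus monotone on each of two complementary arcs, and the same holds for $\sigma$. Hence $\sigma$ has exactly two zeros. It is positive on one of the arcs between them and negative on the other.

Testing \eqref{eq:EL} inside one of these arcs shows that $\lambda_a$ converges to some $\lambda$. Then $\sigma_a\to\sigma$ in $C^2_{\mathrm{loc}}(\{\sigma\ne0\})$, and $H_a$ converges to some $H$. On each arc, $f=|\sigma|$ solves
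\[
f''=\omega-\frac1f,\qquad\tfrac12(f')^2+\log f-\omega f=H,
\]
with $\omega=\lambda$ on the positive arc and $\omega=-\lambda$ on the negative one.

At the maximum of $f$ we have $\omega f\le1$, and equality would force $f$ to be constant. So $\omega f<1$ on the arc, and $f$ is strictly concave. With the change of variable $r=\log f-\omega f$, the integral of $f$ over its arc is a fixed multiple of
\[
\int_{-\infty}^H\frac{f^2}{1-\omega f}\,\frac{dr}{\sqrt{H-r}}=\int_{-\infty}^H\frac{e^{2\omega f}}{1-\omega f}\,\frac{e^{2r}\,dr}{\sqrt{H-r}} .
\]
The factor $e^{2\omega f}/(1-\omega f)$ is larger than $1$ if $\omega>0$, and smaller than $1$ if $\omega<0$. The two arcs carry the same integral, because $\sigma$ has zero mean. Hence $\lambda=0$.

So on both arcs $ff''=-1$ and $\max f=e^H$. Now $\mathcal G\mathcal G''=-1$ on $(0,1)$, and $\mathcal G$ vanishes at the endpoints. By uniqueness for the differential equation, $f$ is a translate of $\ell\,\mathcal G(\cdot/\ell)$, with $\ell=\sqrt{2\pi}\,e^H$. Both arcs have length $\ell$, so $\ell=\pi$.
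\end{proof}

\subsection{Proof of \autoref{thm:cascade}}

\begin{proof}
Consider the stationary dissipation spectrum, that is, the measure $\D^\epsilon$ on $\Z\times\R$ which gives mass $\delta^{-2}|k|^{2s}\E|u_k|^2$ to each wave vector $k$. By \autoref{lem:exp}, all moments of $\|u\|$ are finite. It\^o's formula and stationarity give
\begin{equation}\label{eq:total}
\int d\D^\epsilon=\epsilon\sum_kq(k),\qquad\int|k|^2d\D^\epsilon\le\epsilon\sum_k|k|^2q(k),
\end{equation}
and
\begin{equation}\label{eq:flux}
\begin{aligned}
\Pi^\epsilon_E(\kappa)&=\D^\epsilon(|k|\le\kappa)-\epsilon\sum_{|k|\le\kappa}q(k),\\
\Pi^\epsilon_Z(\kappa)&=\epsilon\sum_{|k|\le\kappa}|k|^2q(k)-\int_{|k|\le\kappa}|k|^2d\D^\epsilon .
\end{aligned}
\end{equation}
By \eqref{eq:total} and \eqref{eq:scal}, $\E\|U^\epsilon\|_s^2\lesssim1$, and the stationary solutions form an admissible family with $h=0$. By \autoref{thm:ldp} and interpolation,
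\begin{equation}\label{eq:conc}
\E\operatorname{dist}_{H^1}(U^\epsilon,\mathcal M_a)\to0 .
\end{equation}
Together with \autoref{lem:profile}, this proves (iii).

For (i) and (ii), we may pass to a subsequence along which $U^\epsilon\to U$ in law in $H^1$ and $\D^\epsilon\to\D$ weakly. Here $U\in\mathcal M_a$ a.s. by \eqref{eq:conc}. By \eqref{eq:total} no mass is lost, so $\D$ has total mass $\Ein+\int q(0,p)\,dp$. Set $\Pi=a^{-2}\E\|U\|_s^2$. We bound $\D$ from below on three disjoint sets.

\emph{The origin.} For fixed $n_1$ and small $\epsilon$,
\[
\D^\epsilon(|k|\le\kappa_\epsilon)\ge a^{-2}\,\E\sum_{|n|\le n_1}|n|^{2s}|U^\epsilon_n|^2 .
\]
Letting $\epsilon\to0$ and then $n_1\to\infty$, we find
\begin{equation}\label{eq:origin}
\Pi\le\liminf\D^\epsilon(|k|\le\kappa_\epsilon)\le\limsup\D^\epsilon(|k|\le\kappa_\epsilon)\le\D(\{0\}).
\end{equation}

\emph{The rest of the line $j=0$.} Let $B=\{j=0,\ p_1\le|p|\le p_2\}$ with $p_1>0$. Take $T_0=1$, and $\kappa<p_1$ in \eqref{eq:Z}. The modes of $\bar Z$ are independent Ornstein-Uhlenbeck processes, up to conjugation. Hence $\av{\|\Op(\mathbf 1_B)Z\|_{s-1}^2}\to\int_Bq\,dp$ in probability. We use \autoref{lem:QL}, stationarity and Fatou's lemma, and then let $\kappa\to0$. This gives $\D(B)\ge\int_Bq\,dp$. As both measures are even, $\D\ge q\,dp$ on $\{j=0,\ p\ne0\}$.

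\emph{The eddies.} Let $b$ be continuous and compactly supported in $\{j\ne0\}$, with $0\le b\le|k|^{2s-2}$. By \autoref{lem:QL} and \autoref{lem:wigner},
\[
\delta^{-2}\av{\langle\Op(b)\xi,\xi\rangle}=\int_0^1\!\!\int_\T\nu_{S^\epsilon}(b)+o_\PP(1).
\]
The left side is non-negative, and its expectation is at most $\D^\epsilon(j\ne0)$. The integral on the right is bounded. We use stationarity and Fatou's lemma, and let $b\uparrow|k|^{2s-2}$. By \eqref{eq:split},
\[
\D(j\ne0)\ge\E\int_\T D(U')=\Ein-\Pi .
\]

The three lower bounds add up to the total mass of $\D$, so all of them are equalities. From \eqref{eq:flux} and \eqref{eq:origin} we conclude that
\[
\Pi^\epsilon_E(\kappa_\epsilon)\to\Pi=a^{-2}\E\|U\|_s^2 .
\]
In $\Pi^\epsilon_Z(\kappa)$, the contributions of the line $j=0$ cancel in the limit. The remaining dissipation is at most $\kappa^2\D(j\ne0)=\kappa^2(\Ein-\Pi)$. By \autoref{lem:min}, $0\le\Ein-\Pi\le C/\log a$. This proves (ii).

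It remains to prove (i). Since $v'$ has zero mean, $2\int_\T\Psi(v')\le\sup|\tau'|\,\|v\|_s^2$. So the supremum defining $a_c^{-2}$ is finite, and it is positive by \autoref{lem:tau}. If $a<a_c$, then $\F(v)>0=\F(0)$ for every $v\ne0$. Hence $\mathcal M_a=\{0\}$ and $\Pi=0$. If $a>a_c$, then $\min\F<0$. The compact set $\mathcal M_a$ then does not contain $0$, and $\Pi\ge a^{-2}\min_{\mathcal M_a}\|v\|_s^2>0$.
\end{proof}

\end{document}
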